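\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

\title[One-cycles on Fano complete intersections]{Tsen's theorem and
one-cycles on Fano complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

{\bf Abstract:} Voisin asked whether, on a rationally connected variety,
the group of one-cycles modulo algebraic equivalence is the second integral
homology group. We prove that it is for all Fano complete intersections in
weighted projective spaces, of any index. More generally, the Lawson homology
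of their one-cycles agrees with singular homology in every degree.

The proof rests on a topological form of Tsen's theorem: over the function
field of a curve, such a variety and all its symmetric powers have acyclic
spaces of rational points. A relative version treats fibrations in Fano
complete intersections or in rational surfaces.

\tableofcontents

\section{Introduction}
The one-cycles on a complex projective variety $X$ form a topological group,
whose homotopy group in degree $k-2$ is the Lawson homology group
$L_1H_k(X)$. There is a natural map
\[
s: L_1H_k(X)\longrightarrow H_k(X,\Z)\,,\qquad k\geq 2\,.
\]
For $k=2$ its source is the group of one-cycles modulo algebraic equivalence,
and $s$ is the cycle class map. Its kernel is then the Griffiths group
${\rm Griff}_1(X)$. When $X$ is smooth and rationally connected, its cokernel
measures the failure of the integral Hodge conjecture for one-cycles. Voisin
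\cite{V2,V3} has asked whether both groups vanish for all such $X$. The
vanishing of ${\rm Griff}_1$ has been open even for Fano complete
intersections: the theorem of Tian and Zong \cite{TZ} excludes index one, and
much less is known in weighted projective spaces.

We answer the question for all these varieties, in every degree $k$.

\begin{thm}\label{main}
Let $X\subset\PP(a_0,\ldots,a_n)$ be the common zero set of weighted
homogeneous complex polynomials of positive degrees $d_1,\ldots,d_c$, with
\begin{equation}\label{ineq}
d_1+\cdots+d_c<a_0+\cdots+a_n\,.
\end{equation}
Then $s:L_1H_k(X)\to H_k(X,\Z)$ is bijective for all $k\geq2$. In particular
${\rm Griff}_1(X)=0$, and $H_2(X,\Z)$ is generated by algebraic curves.
\end{thm}

\noindent For a smooth well-formed complete intersection, (\ref{ineq}) is the
Fano condition. The theorem needs neither smoothness nor genericity. It has
the following relative form, in which the degenerate fibres are arbitrary.

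\begin{thm}\label{main2}
Let $f:X\to Y$ be a surjective morphism of smooth connected complex
projective varieties. Suppose that the generic fibre is birational over
$\C(Y)$ either to a smooth variety defined in a weighted projective space by
equations satisfying (\ref{ineq}), or to a smooth projective geometrically
rational surface. Then:

i) the integral Hodge conjecture for one-cycles holds on $X$ if and only if
it holds on $Y$;

ii) the map $s$ is bijective for all $k\geq2$ on $X$ if and only if the same
is true on $Y$.
\end{thm}

\noindent We do not settle Voisin's question for arbitrary rationally
connected varieties.

\subsection{Background}
On a smooth rationally connected variety, the decomposition of the diagonal
of Bloch and Srinivas \cite{BS} shows that the kernel and cokernel of $s$ are
killed by a positive integer. The problem is therefore one about torsion.
That method cannot remove the torsion, since many Fano hypersurfaces have no
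integral decomposition of the diagonal \cite{To}.

More is known in low dimension. The integral Hodge conjecture for one-cycles
holds on uniruled threefolds \cite{V1} and on Fano fourfolds \cite{HV}, and
Voineagu \cite{Vg} studied the Lawson homology of rationally connected
threefolds and fourfolds. Tian \cite{Ti}, building on his work with Koll\'ar
\cite{KT}, related these questions to local-global principles for zero-cycles
and discussed the expected statement in all degrees.

In arbitrary dimension, Tian and Zong \cite{TZ} proved that
${\rm Griff}_1$ vanishes for Fano complete intersections of index at least two
in $\PP^n$. Minoccheri and Pan \cite{MP} treated weighted complete
intersections whose index exceeds half the dimension. Tian and Zong apply a
connectedness theorem to the variety of polynomial solutions of bounded degree
of the equations of $X$. This is the variety whose non-emptiness proves the
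theorem of Tsen and Lang \cite{La}, and we use it too. We let the degree tend
to infinity and retain only the underlying point of $X$ over the function
field $F$. The resulting space $X(F)$ is a topological version of the space
of rational maps studied by Gaitsgory \cite{Ga}, who proved it homologically
contractible for connected targets covered by open subsets of affine space.

The argument runs as follows:
\[
\begin{array}{ccc}
\left\{\begin{array}{c}\text{more unknowns}\\ \text{than equations}\end{array}\right\}
&\Longrightarrow&
\left\{\begin{array}{c}X(F)\text{ is acyclic}\\ \text{for every }F\end{array}\right\}\\[4mm]
&&\Downarrow\\[2mm]
\left\{\,L_1H_k(X)\cong H_k(X,\Z)\,\right\}
&\Longleftarrow&
\left\{\begin{array}{c}(S^NX)(F)\text{ is acyclic}\\ \text{for every }N\end{array}\right\}
\end{array}
\]

\subsection{Structure of Paper}
Section \ref{prelim} collects the results which we quote. In Section
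\ref{points} we topologize the set of points of a variety over a function
field, and prove a Vietoris theorem for these spaces (see Lemma
\ref{vietoris}). Section \ref{tsen} contains the topological form of Tsen's
theorem.

In Section \ref{symm} we pass to symmetric powers. A point of $S^NX$ involves
a field extension which varies with the point, and we control this variation
through its branch locus (see Lemma \ref{quotient}).

In Section \ref{cycles} we show that the symmetric powers over $\C(t)$ compute
the cone of $s$. We then prove a moving lemma and deduce Theorems \ref{main}
and \ref{main2}.

\section{Preliminary material}\label{prelim}

Varieties are reduced and quasi-projective, but may be reducible. We write
$S^NX$ for the $N$-th symmetric power. Unless the coefficients are indicated,
homology and cohomology are taken in an arbitrary field $\Lambda$, and
assertions about them are made for all $\Lambda$. A space is \emph{acyclic} if
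it has the homology of a point, and a pair is acyclic if its relative homology
vanishes.

\subsection{Inverse systems and semialgebraic sets}
An inverse system $(M_e)_{e\geq0}$ is \emph{pro-zero} if for each $e$ the map
$M_{e'}\to M_e$ vanishes for some $e'\geq e$. This property passes to
subquotients and extensions, hence from the $E_2$-terms of a system of first
quadrant spectral sequences to the abutment in each degree.

Compact semialgebraic sets can be triangulated, compatibly with finitely many
closed semialgebraic subsets. For a pair $(A,A')$ of such sets, singular
cohomology is finite dimensional and equals the sheaf cohomology
$H^*_c(A\setminus A')$. The quotient of a compact semialgebraic set by a
closed semialgebraic equivalence relation is again compact semialgebraic, with
semialgebraic quotient map \cite{Br}.

Our spaces will be increasing unions $A=\bigcup A_e$ of compact semialgebraic
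sets, with each compact subset of $A$ contained in some $A_e$. By duality, a
pair $(A,A')$ of such spaces is acyclic if and only if $H^i(A_e,A'_e)$ is
pro-zero for each $i$.

We shall use the following consequence of the uncountability of $\C$: a
decreasing sequence of non-empty constructible subsets of a complex variety
has non-empty intersection. The word \emph{constructible} always refers to
the Zariski topology.

\subsection{Group completion and Lawson homology}\label{lawson}
For a commutative topological monoid $M$, let $\cA(M)$ be the simplicial
abelian group obtained by group completing the singular complex
${\rm Sing}\,M$ in each degree. We regard it also as a chain complex, with
homology groups $\pi_k\cA(M)$. The notation $H_*(\cA(M))$ means the homology
of the underlying space. Quillen's group completion theorem
\cite[Appendix Q]{FM} states that
\begin{equation}\label{quillen}
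H_*(\cA(M))=H_*(M)[\pi_0(M)^{-1}]\,,
\end{equation}
and the same holds with any simplicial commutative monoid in place of
${\rm Sing}\,M$. A homology isomorphism of simplicial abelian groups is a weak
equivalence. Thus a homomorphism of simplicial commutative monoids which is a
homology isomorphism becomes a quasi-isomorphism after group completion.

Let $X$ be a complex projective variety and $\cC_r(X)$ the monoid of effective
$r$-cycles, topologized as a disjoint union of Chow varieties. Lawson homology
\cite{Law,FM,FG} is given by
\[
L_rH_k(X)=\pi_{k-2r}\,\cA(\cC_r(X))\,,
\]
and $L_0H_k(X)=H_k(X,\Z)$ by the Dold--Thom theorem. By localization and
homotopy invariance \cite{FG}, the map
$(\gamma,z)\mapsto \gamma\times\{\infty\}+z\times\PP^1$ induces a
quasi-isomorphism
\begin{equation}\label{bundle}
\cA(\cC_1(X))\oplus\cA(\cC_0(X))\longrightarrow\cA(\cC_1(X\times\PP^1))\,.
\end{equation}
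The map $(\gamma,t)\mapsto\gamma\times\{t\}$ and the fundamental class of
$\PP^1$ give a homomorphism $L_1H_k(X)\to L_1H_{k+2}(X\times\PP^1)$. Its
component in the second summand of (\ref{bundle}) is the Friedlander--Mazur
operation $s$, which for $k=2$ is the cycle class map \cite{FM,FG}.

\section{Points over a function field}\label{points}

By a \emph{function field} we mean $F=\C(B)$, where $B$ is a smooth connected
projective curve, of genus $g$ say. Fix a point $\infty\in B$ and put
$R_e=H^0(B,\mathcal{O}(e\infty))\subset F$.

\subsection{The topology}
A point of a complex variety $T$ may be viewed as an $F$-point of $T_F$. A
Zariski open subset of $T_F$ meets $T(\C)$ in a Zariski open subset.

\begin{defn}
Let $Y$ be a variety over $F$ and $T$ a complex variety. A map $T(\C)\to Y(F)$
is an \underline{algebraic family} if, Zariski locally near each $t\in T(\C)$,
it is induced by an $F$-morphism to $Y$ from an open neighbourhood of $t$ in
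$T_F$. We give $Y(F)$ the finest topology for which all algebraic families are
continuous, $T(\C)$ having its classical topology.
\end{defn}

Morphisms over $F$ preserve algebraic families and so induce continuous maps.
Open subvarieties give open subspaces.

For $Y$ closed in $\PP^m_F$ the topology is explicit. Let
$Q_e(Y)\subset\PP(R_e^{m+1})$ be the complex projective variety of those
tuples which represent a point of $Y(F)$. The map $q:Q_e(Y)\to Y(F)$ is an
algebraic family. Conversely, clearing denominators shows that every algebraic
family lifts, Zariski locally, to a morphism into some $Q_e(Y)$. Hence
\[
Y(F)=\varinjlim Y_e\,,\qquad Y_e:=q(Q_e(Y))\,,
\]
where $Y_e$ has the quotient topology. The relation $q(x)=q(x')$ is given by
the equations $x_ix'_j=x_jx'_i$, so it is Zariski closed. Therefore $Y_e$ is
compact semialgebraic, the inclusions $Y_e\subset Y_{e+1}$ are closed
embeddings, and every compact subset of $Y(F)$ lies in some $Y_e$. Closed
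subvarieties give closed subspaces. By the local lifting property, morphisms
of projective varieties induce semialgebraic maps on each $Y_e$.

We call a subset of $T\times Y(F)$ \emph{algebraic} if its preimage in every
$T\times Q_e(Y)$ is Zariski closed. This includes subsets of $Y(F)$, when $T$
is a point.

\begin{lem}\label{basic}
Let $Y$ and $Y'$ be projective varieties over $F$.

i) The bijection $(Y\times Y')(F)=Y(F)\times Y'(F)$ is a homeomorphism. So is
the bijection $({\rm Res}_{F'/F}W)(F)=W(F')$, for a projective variety $W$ over
a finite extension $F'$ of $F$.

ii) The image of an algebraic family with projective parameter variety is
compact and algebraic. If $Y(F)$ is the union of an increasing sequence of
algebraic subsets, then each $Y_e$ is contained in one of them.

iii) If $\rho:Y'\to Y$ is finite, then compact subsets of $Y(F)$ have compact
preimages in $Y'(F)$. Suppose also that $\rho$ is bijective on geometric points
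over the complement of a closed subvariety $Z$. Then
\[
H_*(Y'(F),(\rho^{-1}Z)(F))\cong H_*(Y(F),Z(F))\,,
\]
and $Y'(F)\to Y(F)$ is a homeomorphism if $Z$ is empty.
\end{lem}

\begin{proof}
i) The product $Y(F)\times Y'(F)$ is the direct limit of the compact spaces
$Y_e\times Y'_e$. These are quotients of $Q_e(Y)\times Q_e(Y')$, which
parametrizes an algebraic family in $Y\times Y'$. For the second claim, a point
$t\in T(\C)$ has a single preimage under the finite map $T_{F'}\to T_F$. So
each of its neighbourhoods in $T_{F'}$ contains the preimage of a
neighbourhood in $T_F$, and the two sides have the same algebraic families.

ii) For a family $\varphi$ the set $\{\varphi(t)=q(x)\}$ is Zariski closed in
$T\times Q_e(Y)$, and so is its projection to $Q_e(Y)$ when $T$ is projective.
The second claim follows from the uncountability of $\C$.

iii) The height of $y\in Y(F)$ is the degree of the corresponding map
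$B\to\PP^m$. Points of $Y_e$ have height at most $e$, and by Riemann--Roch
points of height at most $e$ lie in $Y_{e+g}$. Since $\rho^*\mathcal{O}(1)$ is
ample, the preimage of a set of bounded height has bounded height. This proves
the first claim. Under the further hypothesis, $\rho$ is bijective on
$F$-points outside $Z$, by Galois descent. It therefore maps
$\rho^{-1}(Y_e\setminus Z(F))$ properly and bijectively, hence
homeomorphically, onto $Y_e\setminus Z(F)$. The remaining claims follow on
letting $e\to\infty$.
\end{proof}

\subsection{Maps with acyclic fibres}
The maps in the next lemma need not be proper, so the classical
Vietoris--Begle theorem does not apply to them.

\begin{lem}\label{vietoris}
Let $Y$ and $Y'$ be projective varieties over $F$.

i) Let $T$ be a complex projective variety and $A'\subset A$ algebraic subsets
of $T\times Y(F)$. If the pair of fibres $(A_t,A'_t)$ is acyclic for all
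$t\in T$, then $(A,A')$ is acyclic.

ii) Let $f:Y'\to Y$ be a morphism and $U\subset Y$ an open subvariety. If
$Y'_y(F)$ is acyclic for all $y\in U(F)$, then $(f^{-1}U)(F)\to U(F)$ is a
homology isomorphism.
\end{lem}

\begin{proof}
We begin with two remarks, valid for any complex variety $T$.

First, for $A$ algebraic put $A_e=A\cap(T\times Y_e)$, with proper projection
$p_e:A_e\to T$. The sheaves $R^ip_{e*}\Lambda$ are constructible. Indeed, the
preimage of $A_e$ in $T\times Q_e(Y)$ maps properly onto $A_e$, and all its
fibre powers over $A_e$ are complex varieties, projective over $T$.
Cohomological descent for proper surjections \cite[\S5.3]{De} gives a first
quadrant spectral sequence of constructible sheaves converging to
$R^*p_{e*}\Lambda$.

Second, an inverse system $(\mathcal{F}_e)$ of constructible sheaves on $T$
with pro-zero stalks is pro-zero. For fixed $e$, the sets of points at which
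$\mathcal{F}_{e'}\to\mathcal{F}_e$ is non-zero form a decreasing sequence of
constructible sets with empty intersection, so one of them is empty.

i) By the first remark, the higher direct images with compact support of
$\Lambda$ under $A_e\setminus A'_e\to T$ are constructible. Their stalks
$H^i(A_{e,t},A'_{e,t})$ are pro-zero. By the second remark and the Leray
spectral sequence, $H^i(A_e,A'_e)$ is pro-zero.

ii) Fix $e_0$, and put $\Omega=U(F)\cap Y_{e_0}$ and
$T=q^{-1}(\Omega)\subset Q_{e_0}(Y)$. Consider the proper maps
$f_e:f^{-1}(\Omega)\cap Y'_e\to\Omega$, and the cohomology sheaves of the cone
of $\Lambda\to Rf_{e*}\Lambda$. Their stalks are the reduced cohomology groups
of the spaces $(Y'_y)_e$, and are pro-zero. Their pull-backs to $T$ are
constructible, by proper base change and the first remark applied to
$A=\{(t,y'):q(t)=f(y')\}$. So these systems are pro-zero on $T$, and hence on
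$\Omega$. It follows that $H_*(f^{-1}E)\cong H_*(E)$ for every compact
semialgebraic $E\subset\Omega$. As $e_0$ varies, such sets $E$ are cofinal
among the compact subsets of $U(F)$, and we pass to the limit.
\end{proof}

\section{The topological Tsen theorem}\label{tsen}

\begin{defn}
A projective variety $X$ over a function field $F$ is a
\underline{Tsen variety} if $X(F')$ is acyclic for every finite extension $F'$
of $F$.
\end{defn}

\begin{thm}\label{tsen-thm}
A subvariety $X\subset\PP(a_0,\ldots,a_n)_F$ defined by equations satisfying
(\ref{ineq}) is a Tsen variety.
\end{thm}

\begin{proof}
The hypothesis is stable under field extension, so it suffices to treat
$X(F)$. Scale the equations $f_j$ so that their coefficients lie in some $R_b$.
Put
\[
W_e=\bigoplus_iR_{a_ie}\,,\qquad V_e=\{x\in W_e: f_1(x)=\cdots=f_c(x)=0\}\,.
\]
The group $\C^*$ acts on $W_e$ with weights $a_i$ and preserves $V_e$. Since
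$f_j(x)\in R_{d_je+b}$, the set $V_e$ is defined by $r=\sum_j\dim R_{d_je+b}$
equations in $m=\dim W_e$ unknowns. By Riemann--Roch,
\[
m-r=e\Big(\sum a_i-\sum d_j\Big)+O(1)\longrightarrow\infty\,.
\]
Let $\Sigma_e=(V_e\setminus0)/\mathbb{R}_{>0}$, a closed subset of a sphere of
dimension $2m-1$. Its complement has the homotopy type of $W_e\setminus V_e$,
which is a union of $r$ affine open sets. By the Andreotti--Frankel theorem and
Mayer--Vietoris, this complement has no homology in degrees $\geq m+r$.
Alexander duality gives
\begin{equation}\label{link}
\tilde H^i(\Sigma_e)=0\,,\qquad -1\leq i\leq m-r-2\,.
\end{equation}
In particular $\Sigma_e$ is non-empty for large $e$.

The projective variety $(V_e\setminus0)/\C^*$ parametrizes an algebraic family
in $X(F)$. Let $E_e$ be its image and $p_e:\Sigma_e\to E_e$ the induced
surjection. We determine the fibres of $p_e$. Given a point of $X(F)$, let $I$
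index its non-zero coordinates and put $k=\gcd(a_i:i\in I)$. The point lies in
the quotient of the torus $\mathbb{G}_m^I$ by the direct factor
$\{(\nu^{a_i/k})_{i\in I}\}$. So it has a representative $(x_i)$ with
coordinates in $F$, and the other representatives are the tuples
$(\nu^{a_i/k}x_i)$, with $\nu\in F^*$ uniquely determined. Clearing
denominators, we see that the $E_e$ exhaust $X(F)$. By Lemma \ref{basic} ii),
they are compact semialgebraic and cofinal among compact subsets.

Suppose that $(x_i)\in V_{e_0}$ and $e\geq e_0$. The tuple $(\nu^{a_i/k}x_i)$
lies in $W_e$ exactly when $\nu\in H^0(B,\mathcal{O}(D))$, where
\[
D=\min_{i\in I}\Big\lfloor\frac{k}{a_i}\big({\rm div}\,x_i+a_ie\infty\big)
\Big\rfloor\ \geq\ k(e-e_0)\infty\,.
\]
Hence all fibres of $p_e$ over $E_{e_0}$ are spheres of dimension at least
$2(e-e_0-g)+1$.

Now fix $i$ and $e_0$, and take $e$ large. In the composition
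\[
\tilde H^i(E_e)\longrightarrow\tilde H^i(E_{e_0})\longrightarrow
\tilde H^i(p_e^{-1}E_{e_0})
\]
the second map is bijective, by the Vietoris--Begle theorem. The composition
factors through $\tilde H^i(\Sigma_e)$, which vanishes by (\ref{link}). So the
first map is zero, and $X(F)$ is acyclic.
\end{proof}

\begin{cor}\label{surfaces}
A smooth projective geometrically rational surface $X$ over $F$ is a Tsen
variety.
\end{cor}

\begin{proof}
Again it suffices to treat $X(F)$. The fibres over $F$-points of the blow-up of
a closed point are points or projective lines. By Theorem \ref{tsen-thm} and
Lemma \ref{vietoris} ii), acyclicity of $X(F)$ is thus a birational invariant
of smooth projective surfaces. By \cite{Is} we may assume that $X$ is a conic
bundle over a conic or a del Pezzo surface. The first case follows from the
same two results.

A del Pezzo surface of degree at most four is a sextic in $\PP(1,1,2,3)$, a
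quartic in $\PP(1,1,1,2)$, a cubic in $\PP^3$ or an intersection of two
quadrics in $\PP^4$ \cite[III.3]{Ko}. Each satisfies (\ref{ineq}). A del Pezzo
surface of degree at least five has an $F$-point \cite[IV.6]{Ko}, and is
therefore birational to $\PP^2_F$ \cite[\S29]{Ma}.
\end{proof}

\section{Symmetric powers}\label{symm}

\begin{thm}\label{sym-thm}
If $X$ is a Tsen variety over $F$, then so is $S^NX$ for every $N\geq0$.
\end{thm}

The main step is a statement about finite quotients. If a finite group $G$
acts on $Y$ and $P$ is a $G$-torsor over $F$, we write $Y^P=(Y\times P)/G$ for
the twisted form.

\begin{lem}\label{quotient}
Let a finite group $G$ act on a projective variety $Y$ over $F$, freely outside
an invariant closed subvariety $Z$. Suppose that $(Y^P(F),Z^P(F))$ is acyclic
for every $G$-torsor $P$ over $F$. Then $((Y/G)(F),(Z/G)(F))$ is acyclic.
\end{lem}

\begin{proof}
Write $\bar Y=Y/G$ and $\bar Z=Z/G$. The fibre of $Y$ over a point
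$y\in\bar Y(F)\setminus\bar Z(F)$ is a $G$-torsor $P_y$. Let
${\rm br}(y)\subset B$ be the branch locus of the normalization of $B$ in
$P_y$. For $b\geq0$ put
\[
I_b=\{(S,y)\in S^bB\times\bar Y(F):\ y\in\bar Z(F)\ \text{ or }\
{\rm br}(y)\subset{\rm supp}\,S\}\,.
\]

We first show that $I_b$ is algebraic. Consider a family $(S_t,y_t)$ over a
complex variety $T$, with all $y_t\notin\bar Z(F)$. We must show that the set
$J=\{t:{\rm br}(y_t)\subset{\rm supp}\,S_t\}$ is Zariski closed. Locally on
$T$, the torsors $P_{y_t}$ come from a torsor over an open subset of
$T\times B$ which meets every curve $\{t\}\times B$.

Suppose that $T$ is smooth and connected, and let $\Delta\subset T\times B$ be
the branch locus of the normalization of $T\times B$ in this torsor. By purity
it is a divisor, and it contains no curve $\{t\}\times B$. We have
${\rm br}(y_t)\subset\Delta_t$ for all $t$. Equality holds over the dense open
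subset of $T$ where $\Delta$ is \'etale over $T$, since there $\{t\}\times B$
is transverse to $\Delta$ and has the same local monodromy. By noetherian
induction it follows that $J$ is constructible for any $T$.

It remains to check that $J=T$ when $T$ is a smooth connected curve in which
$J$ is dense. In this case $\Delta$ has no vertical component, and
$\Delta_t\subset{\rm supp}\,S_t$ for general $t$. So this inclusion holds for
all $t$, as required.

The projection $A_b\subset\bar Y(F)$ of $I_b$ is also algebraic. It consists of
$A_{-1}:=\bar Z(F)$ and the points with at most $b$ branch points. By Lemma
\ref{basic} ii), it suffices to prove that each pair $(A_b,A_{b-1})$ is
acyclic. Let $I'_b\subset I_b$ be the preimage of $A_{b-1}$. The projection
$I_b\setminus I'_b\to A_b\setminus A_{b-1}$ is bijective, and is proper over
each $\bar Y_e$. Hence
\[
H_*(A_b,A_{b-1})\cong H_*(I_b,I'_b)\,.
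\]
By Lemma \ref{vietoris} i), we are reduced to the fibre of $(I_b,I'_b)$ over a
fixed $S\in S^bB$. That is, we must show that $H^i_c(O\cap\bar Y_e)$ is
pro-zero, where $O$ is the set of $y\notin\bar Z(F)$ having exactly $b$ branch
points, all in the support of $S$.

Only finitely many torsors $P$ occur as $P_y$ with $y\in O$, because
$\pi_1(B\setminus{\rm supp}\,S)$ is finitely generated. For each of them there
is a finite morphism $\rho_P:Y^P\to\bar Y$. The $F$-points of its fibre over
$y\notin\bar Z(F)$ are the isomorphisms $P\to P_y$. Put
\[
O^P_e=\rho_P^{-1}(\bar Y_e)\setminus Z^P(F)\,.
\]
The finite group ${\rm Aut}(P)$ acts freely on $O_e^P$. By Lemma \ref{basic}
iii), the sets $\rho_P^{-1}(\bar Y_e)$ are compact, so that the natural
bijection
\[
\coprod_PO^P_e/{\rm Aut}(P)\longrightarrow O\cap\bar Y_e
\]
is proper, hence a homeomorphism. These compact sets are cofinal in $Y^P(F)$,
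so $H^j_c(O^P_e)$ is pro-zero by hypothesis. The Cartan--Leray spectral
sequence
\[
H^i({\rm Aut}(P),H^j_c(O^P_e))\Longrightarrow H^{i+j}_c(O^P_e/{\rm Aut}(P))
\]
completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sym-thm}]
It suffices to treat $F$-points, and $N\geq1$. Let $Z_k\subset S^NX$ be the
closed subvariety of cycles supported on at most $k$ geometric points. By
Lemma \ref{basic} iii), $Z_1(F)$ is homeomorphic to $X(F)$, and so is acyclic.
We show that $(Z_k(F),Z_{k-1}(F))$ is acyclic for $2\leq k\leq N$.

For a partition $\lambda=(\lambda_1,\ldots,\lambda_k)$ of $N$ into $k$ positive
parts, let $G_\lambda$ be its stabilizer in the symmetric group on $k$
letters. Let $D\subset X^k$ be the locus where two coordinates agree. The maps
$(x_i)\mapsto\sum\lambda_ix_i$ define a finite morphism
\[
\coprod_\lambda X^k/G_\lambda\longrightarrow Z_k\,.
\]
The preimage of $Z_{k-1}$ is $\coprod D/G_\lambda$, and elsewhere the morphism
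is bijective on geometric points. By Lemmas \ref{basic} iii) and
\ref{quotient}, it is enough to show that $(X^k)^P(F)$ and $D^P(F)$ are
acyclic for every $G_\lambda$-torsor $P$.

The torsor defines an \'etale $F$-algebra $E=\prod F_i$ of degree $k$. By Lemma
\ref{basic} i), $(X^k)^P(F)=X(E)=\prod X(F_i)$, which is acyclic. A point of
$X(E)$ is a Galois equivariant map from the $k$ geometric points of
${\rm Spec}\,E$ to $X(\bar F)$. It lies in $D^P(F)$ when this map is not
injective. Therefore
\[
D^P(F)=\bigcup_{E'\subsetneq E}X(E')\,,
\]
where $E'$ runs over the proper $F$-subalgebras. This is a finite union of
algebraic subsets, and it is non-empty since $k\geq2$. Every multiple
intersection is again of the form $X(E')$, because
$X(E')\cap X(E'')=X(E'\cap E'')$, and is thus acyclic. By Mayer--Vietoris, so
is the union.
\end{proof}

\section{The space of one-cycles}\label{cycles}

From now on $F=\C(t)$ and $B=\PP^1$.

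\begin{defn}
For a complex variety $X$, put
\[
\cH(X)=\coprod_{N\geq0}(S^NX_F)(F)\,,\qquad K_k(X)=\pi_k\,\cA(\cH(X))\,.
\]
\end{defn}

By Lemma \ref{basic} i), applied to a projective closure, $\cH(X)$ is a
commutative topological monoid. Its elements are the effective zero-cycles on
$X_F$. Equivalently, they are the effective one-cycles on $X\times\PP^1$ with
no vertical component, that is, no component in a fibre $X\times\{t\}$. For a
point, $K_*$ is $\Z$ in degree zero.

\subsection{The exact sequence}

\begin{thm}\label{les}
For a complex projective variety $X$ there is an exact sequence
\[
\cdots\to K_{k+1}(X)\to L_1H_k(X)\xrightarrow{\ s\ }H_k(X,\Z)\to K_k(X)\to
L_1H_{k-1}(X)\to\cdots
\]
where $L_1H_k(X)=0$ for $k<2$.
\end{thm}

Write $\cC=\cC_1(X\times\PP^1)$ and let $\cV\subset\cC$ be the submonoid of
vertical cycles. We compute the cone of $\cA(\cV)\to\cA(\cC)$ in two ways,
using Lemmas \ref{horizontal} and \ref{vertical}. The simplicial spaces
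$M_\bullet$ which occur in them have degeneracies which are inclusions of
unions of components. So the realization $|M_\bullet|$ is weakly equivalent to
the diagonal of ${\rm Sing}\,M_\bullet$.

\begin{lem}\label{horizontal}
The cone of $\cA(\cV)\to\cA(\cC)$ is quasi-isomorphic to $\cA(\cH(X))$.
\end{lem}

\begin{proof}
Let $h:\cC\to\cH(X)$ discard the vertical components. Let $T$ be the
normalization of a component of a Chow variety of cycles of degree $N$ over
$\PP^1$. The universal cycle is finite over an open subset of $T\times\PP^1$
which meets every fibre of the projection to $T$. This open set is normal, so
the cycle defines a morphism from it to $S^NX$ (see \cite[\S6]{SV}). Thus $h$
is an algebraic family on $T$. As normalization is a proper surjection, $h$ is
continuous.

Order $\cC$ by setting $\gamma\leq\gamma'$ when $\gamma'-\gamma\in\cV$. The
nerve of this topological poset is the bar construction $M_p=\cC\times\cV^p$.
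It is a simplicial commutative monoid, augmented to $\cH(X)$ by $h$. The total
complex of $\cA(M_\bullet)$ is quasi-isomorphic to the cone in question. By
Section \ref{lawson}, it suffices to show that $|M_\bullet|\to\cH(X)$ is a
homology isomorphism.

Fix $N$ and an ample class on $X$. Let $\cC_{\leq e}$ be the projective variety
of cycles of degree $N$ over $\PP^1$ and of degree at most $e$ against this
class. Strict chains in $\cC_{\leq e}$ have length at most $e$, so the
realization of its nerve is compact semialgebraic. It maps onto
$h(\cC_{\leq e})$. The fibre over $z$ is the nerve of a poset with a least
element, the closure of $z$, and is contractible. By the Vietoris--Begle
theorem the map is a homology isomorphism. By Lemma \ref{basic} ii), the sets
$h(\cC_{\leq e})$ are cofinal among the compact subsets of $(S^NX_F)(F)$, and
we let $e\to\infty$.
\end{proof}

\begin{lem}\label{vertical}
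Let $\Gamma$ be the simplicial set of a triangulation of $\PP^1$. The map
$(\gamma,t)\mapsto\gamma\times\{t\}$ induces a quasi-isomorphism
$\cA(\cC_1(X))\otimes\Z[\Gamma]\to\cA(\cV)$.
\end{lem}

\begin{proof}
Consider the simplicial monoid $M_p=\cC_1(X)^{\Gamma_p}$, whose structure maps
are given by summation along the fibres of those of $\Gamma$. A point of
$|M_\bullet|$ is a finite configuration in $\PP^1$ with labels in $\cC_1(X)$;
this is McCord's construction \cite{Mc}. Thus
\[
((\gamma_\sigma),u)\longmapsto\sum_{\sigma\in\Gamma_p}
\gamma_\sigma\times\{\sigma(u)\}\,,\qquad u\in\Delta^p\,,
\]
defines a continuous bijection $|M_\bullet|\to\cV$. On cycles of a fixed degree
the source is compact, so the map is a homeomorphism. The same formula
therefore gives a weak equivalence of simplicial monoids from the diagonal of
${\rm Sing}\,M_\bullet$ to ${\rm Sing}\,\cV$. Its group completion is the
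stated map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{les}]
Take $\infty$ to be a vertex of $\Gamma$. By Lemma \ref{vertical} and the
Eilenberg--Zilber theorem,
\[
\cA(\cV)\simeq\cA(\cC_1(X))\oplus\cA(\cC_1(X))[2]\,,
\]
the summands corresponding to $\infty$ and to the fundamental class of $\PP^1$.
The first maps identically to the first summand of (\ref{bundle}). Cancelling
it and using Lemma \ref{horizontal}, we find that $\cA(\cH(X))$ is
quasi-isomorphic to the cone of a map $\cA(\cC_1(X))[2]\to\cA(\cC_0(X))$. This
map induces $s$, by the description in Section \ref{lawson}.
\end{proof}

\subsection{Restriction to open subsets}

\begin{thm}\label{moving}
If $U$ is a dense open subset of a smooth connected complex projective variety
$X$, then $K_*(U)\to K_*(X)$ is an isomorphism. In particular $K_*$ is a
birational invariant of such varieties.
\end{thm}

We use residual cycles, as in the moving lemmas of Chow and of Friedlander and
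Lawson \cite{FL}. Over $F$, one projection suffices for a whole compact set of
cycles, by the following lemma.

\begin{lem}\label{generic}
Let $E\subset\cH(X)$ be compact. Let $Z\subset X_F\times\mathbb{A}^r_F$ be a
closed subset containing no geometric fibre $\{x\}\times\mathbb{A}^r$. Then
there is $\alpha\in F^r$ such that $(x,u\alpha)\notin Z$ for all $u\in\C^*$ and
all geometric points $x$ in the support of a member of $E$.
\end{lem}

\begin{proof}
The set $E$ lies in finitely many of the sets $(S^NX_F)_e$. For each such $N$,
the pairs $(z,v)$ with $(x,v)\in Z$ for some $x$ in the support of $z$ form a
closed subset $Z'\subset S^NX_F\times\mathbb{A}^r_F$. It contains no fibre
$\{z\}\times\mathbb{A}^r$. Choose finitely many equations for $Z'$ with
coefficients in $\C[t]$, and substitute coordinates of $z\in E$ lying in $R_e$.
For each $z$, one of the equations gives a non-zero polynomial
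$g_z\in\C[t,v_1,\ldots,v_r]$ vanishing on $Z'_z$. Its degree is less than an
integer $\delta$ independent of $z$. Put $\alpha_i=t^{\delta^i}$. The
substitution $v=u\alpha$ sends distinct monomials of $g_z$ to non-zero
multiples of distinct powers of $t$. Hence $g_z(t,u\alpha)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moving}]
Let $n=\dim X\geq1$ and $D=X\setminus U$, and embed $X$ in $\PP^m$, with degree
$d$. Let $E\subset\cH(X)$ be a finite union of sets $(S^NX_F)_e$.

A linear projection with centre disjoint from $X$ defines a finite flat
morphism $\pi:X\to\PP^n$. The residual cycle
$\pi^*\pi_*x-x\in S^{d-1}X$ depends algebraically on $(x,\pi)$. For fixed $x$
and general $\pi$ it is supported in $U$. Indeed, a general linear space of
codimension $n$ through $x$ meets $X$ in a finite set, is transverse to $X$ at
$x$, and meets $D$ at most in $x$. Apply Lemma \ref{generic}, with
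$\mathbb{A}^r$ the space of matrices of linear projections. We obtain a finite
flat morphism $\pi:X_F\to\PP^n_F$ such that
\[
\rho(z):=\pi^*\pi_*z-z\in\cH(U)\,,\qquad z\in E\,.
\]
Apply the lemma again, to the set of pairs $(x,v)$, with $v$ a square matrix of
size $n+1$, for which $1+v$ is singular or $(1+v)\pi(x)\in\pi(D)$. We obtain a
matrix $\alpha$ such that
\[
\varphi_u(z):=\pi^*(1+u\alpha)_*\pi_*z\in\cH(U)\,,\qquad z\in E\,,\quad
u\in\C^*\,.
\]
The maps $\rho$ and $\varphi$ come from algebraic families, so they are
continuous on $E$ and on $\C\times E$. Also $\varphi_0(z)=z+\rho(z)$, which
lies in $\cH(U)$ whenever $z$ does.

Write $\cA_U=\cA(\cH(U))$ and $\cA_X=\cA(\cH(X))$, with natural map
$j:\cA_U\to\cA_X$. The homotopy classes of maps from the polyhedron $E$ to
$\cA_U$ form an abelian group. In it put $\psi=[\varphi_1]-[\rho]$. The
homotopy $\varphi_u$, $0\leq u\leq1$, shows that:

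\medskip

(a) $j\psi$ is the class of the inclusion $E\subset\cH(X)$;

(b) for a map $\iota$ from a compact polyhedron to $E\cap\cH(U)$, the class
$\psi\iota$ is the class of $\iota$ in $\cA_U$.

\medskip

\noindent As $E$ is arbitrarily large, (a) shows that $j$ is surjective on
$\pi_0$ and that the image of $j_*$ contains that of $H_*(\cH(X))$. By
(\ref{quillen}), $j_*$ is surjective.

Now take a class in the kernel of $j_*$. After a translation it comes from some
$\xi\in H_*(\cH(U))$. By (\ref{quillen}), the image of $\xi$ in $H_*(\cH(X))$
is killed by translation by some $w\in\cH(X)$. The construction above joins
$w+\rho(w)$ to a point of $\cH(U)$, so we may take $w\in\cH(U)$. Translating
$\xi$ by $w$, we may then assume that $\xi$ is supported in $E\cap\cH(U)$ and
vanishes in $H_*(E)$, for some $E$. By (b), its image in $H_*(\cA_U)$ is
$\psi_*(0)=0$. Thus $j$ is a homology isomorphism, and hence a weak
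equivalence.
\end{proof}

\subsection{Complete intersections and their fibrations}
We record two consequences of Theorem \ref{les}. The map $s$ is bijective for
all $k\geq2$ if and only if $K_k(X)=0$ for all $k\geq2$. Moreover, $K_2(X)$ is
the quotient of $H_2(X,\Z)$ by the classes of curves.

\begin{proof}[Proof of Theorem \ref{main}]
By Theorems \ref{tsen-thm} and \ref{sym-thm}, every space $(S^NX_F)(F)$ is
acyclic. So the degree map $\cH(X)\to\mathbb{N}$ is a homology isomorphism, and
$K_k(X)=0$ for $k>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Spread the given model of the generic fibre out to a smooth projective morphism
$W\to U$, where $U\subset Y$ is open and dense. After shrinking $U$, every
fibre is defined by equations satisfying (\ref{ineq}), or is a geometrically
rational surface. By Theorem \ref{tsen-thm} and Corollary \ref{surfaces}, the
fibre over any point of $U$ with values in a function field is a Tsen variety.
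Choose a smooth projective compactification $X'$ of $W$ with a morphism to $Y$.
The preimage of $U$ in $X'$ is $W$, since $W$ is proper over $U$.

Consider $S^NX'_F\to S^NY_F$ and a point $z=\sum m_iy_i$ of $(S^NU_F)(F)$,
where the $y_i$ are distinct closed points with residue fields $F_i$. The fibre
over $z$ receives a finite morphism from
$\prod{\rm Res}_{F_i/F}S^{m_i}W_{y_i}$, which is bijective on geometric points.
By Lemma \ref{basic}, its space of $F$-points is
\[
\prod_i(S^{m_i}W_{y_i})(F_i)\,,
\]
which is acyclic by Theorem \ref{sym-thm}. By Lemma \ref{vietoris} ii), the map
$\cH(W)\to\cH(U)$ is a homology isomorphism. Together with Theorem
\ref{moving}, this gives
\[
K_*(X)\cong K_*(X')\cong K_*(W)\cong K_*(U)\cong K_*(Y)\,.
\]
Claim ii) follows. For i), recall that the rational Hodge conjecture holds for
one-cycles, and that the quotient of $H_2(X,\Z)$ by the integral Hodge classes
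is torsion free. So the group of integral Hodge classes modulo classes of
curves is the torsion subgroup of $K_2(X)$, and likewise for $Y$.
\end{proof}

\begin{cor}
The map $s$ is bijective for all $k\geq2$ on a smooth connected projective
variety $X$ in each of the following cases:

i) $X$ is birational to a tower of fibrations as in Theorem \ref{main2} over a
curve or a projective space;

ii) $X$ is the intersection of ample divisors $D_1,\ldots,D_c$ in a smooth
projective toric variety $P$, with $-K_P-\sum D_j$ ample.
\end{cor}

\begin{proof}
The assertion is clear for a curve, and holds for a projective space by Theorem
\ref{main}. So i) follows from Theorems \ref{main2} and \ref{moving}.

In case ii), the fan of $P$ has a primitive collection with sum zero
\cite{Ba}. Hence $P$ has an open subset $\PP^l\times(\C^*)^r$ with $l\geq1$. A
line $\ell$ in a fibre $\PP^l$ has $-K_P\cdot\ell=l+1$, so that
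$\sum D_j\cdot\ell\leq l$. Thus $X$ meets every fibre, in a subvariety defined
by equations satisfying (\ref{ineq}). The generic one is smooth because $X$
is, and i) applies.
\end{proof}

\section{Discussion}\label{discussion}

The proof of Theorem \ref{main} has two independent parts:
\begin{itemize}
\item[$\bullet$] the inequality (\ref{ineq}) makes $X_F$ a Tsen variety;
\item[$\bullet$] if $X_F$ is a Tsen variety, then $s$ is bijective for all
$k\geq2$.
\end{itemize}
Only the first uses the equations of $X$. Voisin's question would therefore
have a positive answer in general if every smooth projective rationally
connected variety over a function field were a Tsen variety. Graber, Harris and
Starr \cite{GHS} proved that $X(F)$ is non-empty for such varieties. We do not
know whether it is always connected.

For a complex projective variety $X$, the groups $K_*(X)$ play the role of the
Kato homology considered in \cite{Ti}. The arithmetic applications given there
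require the corresponding statements over the algebraic closure of a finite
field. The dimension count of Theorem \ref{tsen-thm} is available in any
characteristic. The other steps would have to be carried out in \'etale
cohomology, and in Section \ref{symm} one would have to allow for wild
ramification and inseparable extensions. We have not done this here.

\begin{thebibliography}{99}

\bibitem{Ba} V. Batyrev, \emph{On the classification of smooth projective toric
varieties}, T\^ohoku Math. J. 43 (1991), 569--585.

\bibitem{BS} S. Bloch, V. Srinivas, \emph{Remarks on correspondences and
algebraic cycles}, Amer. J. Math. 105 (1983), 1235--1253.

\bibitem{Br} G. Brumfiel, \emph{Quotient spaces for semialgebraic equivalence
relations}, Math. Z. 195 (1987), 69--78.

\bibitem{De} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44
(1974), 5--77.

\bibitem{FG} E. Friedlander, O. Gabber, \emph{Cycle spaces and intersection
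theory}, in: Topological Methods in Modern Mathematics, Publish or Perish,
1993, 325--370.

\bibitem{FL} E. Friedlander, H. B. Lawson, \emph{Moving algebraic cycles of
bounded degree}, Invent. Math. 132 (1998), 91--119.

\bibitem{FM} E. Friedlander, B. Mazur, \emph{Filtrations on the homology of
algebraic varieties}, with an appendix by D. Quillen, Mem. Amer. Math. Soc. 110
(1994), no. 529.

\bibitem{Ga} D. Gaitsgory, \emph{Contractibility of the space of rational
maps}, Invent. Math. 191 (2013), 91--196.

\bibitem{GHS} T. Graber, J. Harris, J. Starr, \emph{Families of rationally
connected varieties}, J. Amer. Math. Soc. 16 (2003), 57--67.

\bibitem{HV} A. H\"oring, C. Voisin, \emph{Anticanonical divisors and curve
classes on Fano manifolds}, Pure Appl. Math. Q. 7 (2011), 1371--1393.

\bibitem{Is} V. Iskovskikh, \emph{Minimal models of rational surfaces over
arbitrary fields}, Math. USSR Izv. 14 (1980), 17--39.

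\bibitem{Ko} J. Koll\'ar, \emph{Rational Curves on Algebraic Varieties},
Springer, 1996.

\bibitem{KT} J. Koll\'ar, Z. Tian, \emph{Stable maps of curves and algebraic
equivalence of 1-cycles}, Duke Math. J. 174 (2025).

\bibitem{La} S. Lang, \emph{On quasi algebraic closure}, Ann. of Math. 55
(1952), 373--390.

\bibitem{Law} H. B. Lawson, \emph{Algebraic cycles and homotopy theory}, Ann. of
Math. 129 (1989), 253--291.

\bibitem{Ma} Yu. Manin, \emph{Cubic Forms}, second edition, North-Holland, 1986.

\bibitem{Mc} M. McCord, \emph{Classifying spaces and infinite symmetric
products}, Trans. Amer. Math. Soc. 146 (1969), 273--298.

\bibitem{MP} C. Minoccheri, X. Pan, \emph{1-cycles on Fano varieties},
preprint, 2017.

\bibitem{SV} A. Suslin, V. Voevodsky, \emph{Singular homology of abstract
algebraic varieties}, Invent. Math. 123 (1996), 61--94.

\bibitem{Ti} Z. Tian, \emph{Local-global principle and integral Tate conjecture
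for certain varieties}, J. Amer. Math. Soc. 38 (2025).

\bibitem{TZ} Z. Tian, H. R. Zong, \emph{One-cycles on rationally connected
varieties}, Compos. Math. 150 (2014), 396--408.

\bibitem{To} B. Totaro, \emph{Hypersurfaces that are not stably rational},
J. Amer. Math. Soc. 29 (2016), 883--891.

\bibitem{Vg} M. Voineagu, \emph{Semi-topological K-theory for certain
projective varieties}, J. Pure Appl. Algebra 212 (2008), 1960--1983.

\bibitem{V1} C. Voisin, \emph{On integral Hodge classes on uniruled or
Calabi--Yau threefolds}, Adv. Stud. Pure Math. 45 (2006), 43--73.

\bibitem{V2} C. Voisin, \emph{Some aspects of the Hodge conjecture}, Jpn. J.
Math. 2 (2007), 261--296.

\bibitem{V3} C. Voisin, \emph{Birational invariants and decomposition of the
diagonal}, in: Birational Geometry of Hypersurfaces, Lect. Notes Unione Mat.
Ital. 26, Springer, 2019, 3--71.

\end{thebibliography}

\end{document}
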